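\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\<{\langle}
\def\>{\rangle}
\def\lm{\lambda}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\A{\mathcal A}
\def\X{\mathcal X}
\def\J{\mathbf J}
\def\s{\mathbf s}
\def\St{\mathrm{St}}
\def\GL{\mathrm{GL}}
\def\Wf{W_{\mathrm f}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rat}{rat}
\renewcommand\epsilon{\varepsilon}
\renewcommand\phi{\varphi}

\title{On the error in Lusztig's character formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Lusztig's formula gives the dimension of every restricted simple module of a simple algebraic group in characteristic $p$ with relative error $O(h^{13}/\log p)$, where $h$ is the Coxeter number. Thus Lusztig's conjecture is asymptotically true beyond a singly exponential bound, uniformly in the highest weight. We also prove that no polynomial bound makes it approximately true for weight multiplicities: for $\GL_n$ with $n$ large and every prime $n<p\le n^{c\sqrt{\log n}}$, the formula overestimates some of them by a factor of at least $\exp(n^{1-\epsilon})$.
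\end{abstract}

\maketitle

\section{Introduction}

Lusztig's conjecture predicts that the character $L_p(\lm)$ of a restricted simple module of a reductive group in characteristic $p$ equals a character $L_0(\lm)$ given by Kazhdan--Lusztig polynomials. Andersen, Jantzen and Soergel~\cite{AJS} proved this for $p$ large with respect to the root system. Fiebig~\cite{F1,F2} made the bound explicit by studying how Bott--Samelson sheaves on moment graphs decompose. His bound contains the factorial of the rank of a Bott--Samelson stalk and is at least doubly exponential in the rank of the group. Shchigolev~\cite{Sh} encoded these decompositions in an invariant called the {\it defect}. He showed that, under the GKM-property, its part coming from stalks of rank at most~$3$ does not depend on~$p$.

Williamson~\cite{W1} then proved that the conjecture fails for primes exponentially large in the rank; see also the recent paper~\cite{GLTV}. The correct formula~\cite{RW} involves $p$-Kazhdan--Lusztig polynomials. These results do not say how large the difference between $L_p(\lm)$ and $L_0(\lm)$ is, and this is the question that we consider here.

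The difference $L_0(\lm)-L_p(\lm)$ has nonnegative coefficients. So we measure it by evaluating both characters at positive real points $t$ of the torus, the point $t=1$ giving dimensions. Our first result (Theorem~\ref{theorem:A}) is that
$$
1-\frac{Ch^{13}}{\log p}\;\le\;\frac{L_p(\lm)(t)}{L_0(\lm)(t)}\;\le\;1
$$
for all simple groups, all primes $p>h$, all restricted $\lm$ and all $t$. Here $h$ is the Coxeter number and $C$ is an absolute constant. Hence Lusztig's formula is accurate to within any given percentage once $p$ exceeds a singly exponential bound. No primes and no weights have to be excluded.

One could hope that such a statement already holds for $p$ polynomial in $h$, that is, that the counterexamples are numerically negligible. Our second result (Theorem~\ref{theorem:B}) shows that they are not. For $\GL_n$ with $n$ large and every prime $n<p\le n^{c_\epsilon\sqrt{\log n}}$, we find a restricted $\lm$ and a point $t$ with
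$$
\frac{L_p(\lm)(t)}{L_0(\lm)(t)}\;\le\;\exp(-n^{1-\epsilon}).
$$
In particular, some weight multiplicity is smaller than predicted by this factor.

The proof of the first result has two parts. Fiebig~\cite{F2} and Libedinsky~\cite{Li} make $p$ so large that it does not divide certain determinants. We bound instead the power of $p$ that divides them, relative to the size of the matrix. This kind of argument is familiar from L\"uck's approximation theorem~\cite{Lueck}. It shows that defects are almost independent of $p$ (Proposition~\ref{proposition:defect}). However, such an estimate does not survive the alternating sums that normally lead from defects to simple characters. The main step is therefore to write $L_0(\lm)(t)$ as a {\it positive} combination of defects of sequences whose length is polynomial in $h$ and independent of $p$ and $\lm$. We do this with two tools from spline theory: the subdivision of Lane and Riesenfeld~\cite{LR} and Boehm's knot insertion~\cite{Bo}, the latter in the Chebyshevian form of~\cite{Po} (Section~\ref{splines}).

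For the second result, we produce torsion from an Euler class, as Williamson does in~\cite{W2}. The new feature is that the rank conditions of the Schubert varieties involved differ by at most~$3$, however large $p$ is (Lemma~\ref{lemma:torsion}). Positivity of the dual canonical basis then implies that the highest weight of the additional composition factor has a predicted character of comparable size (Lemma~\ref{lemma:lipschitz}).

The two results place the threshold for the approximate validity of Lusztig's formula between $n^{c\sqrt{\log n}}$ and $\exp(Cn^{13})$. We do not close this gap, and we do not know whether the second result holds at $t=1$. Nor do we improve the bound for the exact equality $L_p(\lm)=L_0(\lm)$.

\section{Notation and definitions}

\subsection{Characters} Let $G$ be either $\GL_n$ or a simple simply connected group over an algebraically closed field of characteristic $p>h$. We denote by $X$, $X^+$, $R$ and $\Wf$ its weight lattice, dominant weights, roots and Weyl group, and by $w_0$ the longest element of $\Wf$. Let $\rho$ be half the sum of the positive roots. For $\GL_n$, we take $\rho=(n-1,\ldots,0)$ instead. The letter $C$ denotes absolute constants, not always the same.

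The linear maps $f\mapsto\bar f$ and $f\mapsto f^{[p]}$ of $\R[X]$ take $e^y$ to $e^{-y}$ and $e^{py}$ respectively. We set
$$
\Delta_y:=\sum_{u\in\Wf}(-1)^{\ell(u)}e^{u(y)},\qquad \chi(\lm):=\Delta_{\lm+\rho}/\Delta_\rho,\qquad \St:=\Delta_{p\rho}/\Delta_\rho .
$$
For $\Wf$-invariant $f$ and $g$, let $\<f,g\>$ be the constant term of $f\Delta_\rho\,\overline{g\Delta_\rho}/|\Wf|$. The Weyl characters $\chi(\lm)$, $\lm\in X^+$, are orthonormal for this form.

A {\it positive point} is a homomorphism $t:X\to\R_{>0}$, written $y\mapsto t^y$. We denote by $f(t)$ the value of $f\in\R[X]$ at $t$.

\subsection{Simple and tilting characters} For $\lm\in X^+$, let $L_p(\lm)$ and $T_p(\lm)$ be the characters of the simple and the indecomposable tilting $G$-modules with highest weight $\lm$. Let $L_0(\lm)$ and $T_0(\lm)$ be their analogues for the quantum group at a complex primitive $p$th root of unity. For restricted $\lm$, the character $L_0(\lm)$ is the one predicted by Lusztig's conjecture (cf.~\cite[Chapter II.H]{J}).

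Each $L_0(\lm)$ is the character of a $G$-module with highest weight $\lm$~\cite{Lu}. Hence
$$
\rat(\lm,t):=L_p(\lm)(t)/L_0(\lm)(t)\le1
$$
for any positive point $t$. For restricted $\lm$ and $\kappa\in X^+$, the tensor product theorems of Steinberg and Lusztig give
\begin{equation}\label{eq:steinberg}
L_p(\lm+p\kappa)=L_p(\lm)L_p(\kappa)^{[p]},\qquad L_0(\lm+p\kappa)=L_0(\lm)\chi(\kappa)^{[p]}.
\end{equation}

\subsection{Defects} Let $W$ be the Weyl group of a finite or affine flag variety and $c\in\{0,p\}$. We denote by ${}^cP_{y,w}$ the total rank of the stalk at $y$ of the indecomposable parity sheaf of $w$ with coefficients of characteristic $c$~\cite{JMW}. Under the GKM-property, these are the ranks of the stalks of Braden--MacPherson sheaves~\cite{FW}. We impose no GKM-restriction.

The elements ${}^cb_w:=\sum_y{}^cP_{y,w}\,y$ form a basis of $\Z[W]$. It is the specialization at $v=1$ of the Kazhdan--Lusztig basis or of the $p$-canonical basis~\cite{JW}. We have
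$$
{}^pb_w=\sum_{x\le w}a_{x,w}\,{}^0b_x,\qquad a_{x,w}\ge0,\quad a_{w,w}=1 .
$$
The graded versions of the numbers $a_{x,w}$ also have nonnegative coefficients.

For a finite parabolic subgroup $W_J$ with longest element $w_J$, let $b_J$ be the sum of its elements. For a sequence $\J=(J_0,\ldots,J_r)$ of such subsets $J$, we set $\ell(\J):=\sum_i\ell(w_{J_i})$ and write
$$
b_\J:=b_{J_0}\cdots b_{J_r}=\sum_w m^c_w(\J)\;{}^cb_w .
$$
The number $m^c_w(\J)\ge0$ counts the summands indexed by $w$ of the corresponding generalized Bott--Samelson sheaf. If all $J_i$ are singletons, these are the coefficients of the defect of~\cite{Sh} at $v=1$.

\section{From defects to simple characters}

In Sections~\ref{reduced}--\ref{splines}, the group $G$ is one of $\GL_n$, $\mathrm{Spin}_{2n+1}$, $\mathrm{Sp}_{2n}$, $\mathrm{Spin}_{2n}$ with $n\ge4$. We take $W=\Wf\ltimes\Z R$, with parity sheaves on the affine flag variety of the Langlands dual group.

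We let $W$ act on $X\otimes\R$, the translations being by $p\Z R$. The closed alcove
$$
\A:=\{x\mid 0\le\<x,\alpha^\vee\>\le p\text{ for all positive }\alpha\in R\}
$$
meets each orbit exactly once. The stabilizer $W_a$ of any $a\in\A$ is a finite parabolic subgroup.

\subsection{Reduced expressions}\label{reduced}

\begin{lemma}\label{lemma:reduced}
One can choose a reduced expression $\underline x$ for each $x\in W$ so that the following holds: if $s$ is a simple reflection and $xs>x$, then $\underline x\,s$ and $\underline{xs}$ are connected by at most $\ell(xs)^2/2$ braid moves.
\end{lemma}
\begin{proof}
Choose generic points $o_x\in x(\A)$ and read $\underline x$ off the gallery crossed by the segment $[o_e,o_x]$. Let $z$ move along $[o_x,o_{xs}]$, which crosses only one reflection hyperplane. The broken line $o_e,z,o_{xs}$ crosses each hyperplane at most once. So for generic $z$ it defines a reduced expression of $xs$, equal to $\underline x\,s$ at the beginning and to $\underline{xs}$ at the end.

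This expression changes by one braid move each time $[o_e,z]$ meets an intersection of two hyperplanes separating $o_e$ from $o_{xs}$, and does not change otherwise. There are at most $\ell(xs)^2/2$ such intersections. Each of them meets the triangle $o_e,o_x,o_{xs}$ at most once.
\end{proof}

\subsection{Comparison of defects} For $l\ge1$, we set $\delta(l):=C_0\,l^3\log(2l)/\log p$, where $C_0$ is a sufficiently large absolute constant.

\begin{proposition}\label{proposition:defect}
If $\ell(\J)\le l$, then $m^p_w(\J)\ge(1-\delta(l))\,m^0_w(\J)$ for any $w\in W$.
\end{proposition}
\begin{proof}
We use the Hecke category over $\Z$ in its bimodule form~\cite{EW,Abe}, for a Kac--Moody root datum whose simple roots and simple coroots are parts of bases. Let $S$ be the symmetric algebra of its weight lattice. As in~\cite{F2,Sh}, the Bott--Samelson bimodule $\X(\s)$ of a sequence $\s$ embeds in $\bigoplus_\sigma S$, where $\sigma$ runs over the subsequences of $\s$. This is the restriction of the equivariant cohomology of the Bott--Samelson variety to the fixed points.

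Morphisms thus become matrices of rational functions. All denominators below are products of real roots, so we can evaluate these matrices by sending every simple root to $1$. The {\it norm} of a morphism is the largest sum of absolute values in a row of the result. It is submultiplicative.

Let $\alpha$ be a simple root and $\ell(y)\le l$. Then the height of $y(\alpha)$ is a nonzero integer of absolute value at most $Cl$. Indeed, this height is $\<\alpha,y^{-1}\hat\rho^\vee\>$, where $\hat\rho^\vee$ takes the value $1$ on simple roots. The difference $\hat\rho^\vee-y^{-1}\hat\rho^\vee$ is a sum of $\ell(y)$ real coroots, and pairings of real roots and coroots are bounded in affine type.

The generating morphisms are the dots, the trivalent vertices and the braid morphisms. Their matrices belong to a fixed finite list of matrices in at most two simple roots. Tensoring a generator with identities produces a block diagonal matrix, whose blocks are obtained by applying elements $y$ to the entries. So on sequences of length at most $l$, it has norm at most $(2l)^C$.

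Let $\s_i$ be a reduced expression of $w_{J_i}$. Its Bott--Samelson variety maps birationally onto the flag variety of $W_{J_i}$. Push-forward followed by pull-back is therefore an idempotent $e_i$ of $\X(\s_i)$ defined over $\Z$, whose image has class $b_{J_i}$ over any field. By the fixed point formula, each nonzero entry of $e_i$ is a ratio of two products of $\ell(w_{J_i})$ roots. Hence $e:=e_0\otimes\cdots\otimes e_r$ is an idempotent of $\X(\s)$, where $\s:=\s_0\cdots\s_r$, of norm at most $(2l)^{Cl}$.

For each subsequence $\sigma$ with product $w$, take a light leaf $\Lambda_\sigma:\X(\s)\to\X(\underline w)$ and its flip $\Lambda_\sigma^*$~\cite{Li,EW}. By Lemma~\ref{lemma:reduced}, we can choose it to be a product of at most $3l^3$ generators. If $\deg\Lambda_\sigma+\deg\Lambda_\tau=0$, let $\Phi_{\sigma,\tau}\in\Z$ be the coefficient of the identity in $\Lambda_\sigma e\Lambda^*_\tau$ modulo morphisms factoring through elements smaller than $w$. Otherwise set $\Phi_{\sigma,\tau}:=0$. Then $\Phi$ is the local intersection form of the image of $e$, and $m^c_w(\J)$ is its rank in characteristic $c$ (cf.~\cite{JW}).

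The above coefficient is the diagonal entry of the matrix of $\Lambda_\sigma e\Lambda^*_\tau$ at the full subsequence of $\underline w$. Therefore $|\Phi_{\sigma,\tau}|\le(2l)^{Cl^3}$.

Set $m:=m^0_w(\J)\le2^l$ and $m':=m^p_w(\J)$. By the Smith normal form, every $m\times m$ minor of $\Phi$ is divisible by $p^{m-m'}$. One of these minors is nonzero, whence
$$
p^{m-m'}\le\bigl(m\,(2l)^{Cl^3}\bigr)^m .
$$
It remains to take logarithms.
\end{proof}

\subsection{Tilting characters} Let $a\in\A$, and let $\J=(J_0,\ldots,J_r)$ be such that $W_{J_0}=\Wf$ and $b_\J$ is right $W_a$-invariant. We denote by $F_{\J,a}$ the function supported on $Wa$ whose value at $y(a)$ is the coefficient of $y$ in $b_\J$. If $a\in X$, we consider it as a $\Wf$-invariant element of $\Z[X]$.

We need the following known facts.

\begin{proposition}\label{proposition:tilting}
Let $p>2h$. For restricted $\lm$, set $\hat\lm:=(p-1)(\rho-w_0\rho)+w_0\lm$.
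\begin{enumerate}
\item Let $a\in\A\cap X$, let $w$ be maximal in $\Wf wW_a$ and let $\mu(w)$ be the dominant weight in $\Wf w(a)$. Then for $c\in\{0,p\}$,
$$
T_c\bigl((p-1)\rho+\mu(w)\bigr)=\St\cdot\sum_{y\in W/W_a}{}^cP_{y,w}\,e^{y(a)} .
$$
\item For $\kappa\in X^+$, the character $T_0(\hat\lm+p\kappa)$ is that of the projective cover of the quantum simple module with highest weight $\lm+p\kappa$.
\item We have $T_p(\hat\lm+p\kappa)=T_p(\hat\lm)T_p(\kappa)^{[p]}$. The tilting module with highest weight $\hat\lm$ restricts to the projective cover of the simple $G_1T$-module with highest weight $\lm$.
\end{enumerate}
\end{proposition}

For regular $a$, part (1) is the tilting character formula (\cite{AMRW} for $c=p$ and~\cite{So1} for $c=0$) combined with the comparison of the spherical and antispherical bases in~\cite[Section~1.6]{RW}. The singular case follows by translation~\cite[II.E.11]{J}. For (2), see~\cite{An}; for (3), see~\cite[II.E.9]{J}.

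\begin{corollary}\label{corollary:pairing}
Let $p>2h$, $a\in\A\cap X$ and $\ell(\J)\le l$. For restricted $\lm$ and $\kappa\in X^+$, we have
$$
\bigl\<\St\,F_{\J,a},\,L_p(\lm)\chi(\kappa)^{[p]}\bigr\>\ge(1-\delta(l))\,\bigl\<\St\,F_{\J,a},\,L_0(\lm)\chi(\kappa)^{[p]}\bigr\> .
$$
\end{corollary}
\begin{proof}
As $b_\J$ is invariant on both sides, only elements $w$ maximal in $\Wf wW_a$ occur in its expansion. So part (1) gives
$$
\St\,F_{\J,a}=\sum_wm^c_w(\J)\,T_c\bigl((p-1)\rho+\mu(w)\bigr).
$$
The highest weights in this sum are distinct and have the form $\hat\lm'+p\kappa'$ with $\lm'$ restricted and $\kappa'\in X^+$. For $\GL_n$, we take $\lm'$ in a set of representatives modulo $p(1,\ldots,1)$ containing $\lm$.

The form $\<\cdot,\cdot\>$ is the Euler characteristic of $\mathrm{Ext}$. Hence part (2) with~(\ref{eq:steinberg}), and part (3) with the Hochschild--Serre spectral sequence for $G_1$, give
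\begin{align*}
\bigl\<T_0(\hat\lm'+p\kappa'),L_0(\lm)\chi(\kappa)^{[p]}\bigr\>&=\delta_{\lm,\lm'}\,\delta_{\kappa,\kappa'},\\
\bigl\<T_p(\hat\lm'+p\kappa'),L_p(\lm)\chi(\kappa)^{[p]}\bigr\>&=\delta_{\lm,\lm'}\<T_p(\kappa'),\chi(\kappa)\>\ge\delta_{\lm,\lm'}\,\delta_{\kappa,\kappa'}.
\end{align*}
Now apply Proposition~\ref{proposition:defect}.
\end{proof}

\subsection{Layers} We identify $X\otimes\R$ with $\R^n$ in the standard way, so that $\Z R\subset\Z^n\subset X$. Let $\Gamma$ be the group of transformations of $\R$ generated by $x\mapsto-x$ and $x\mapsto x+p$. Any element of $W$ permutes the coordinates and applies elements of $\Gamma$ to them. The alcove $\A$ is defined by inequalities of the form $x_i\ge\gamma(x_j)$ or $x_i\le\gamma(x_j)$ with $\gamma\in\Gamma$.

\begin{definition}
A grid is a nonempty locally finite $\Gamma$-stable subset of $\R$. A layer from a grid $Y$ to a grid $Y'$ is an operator $(Mu)(x')=\sum_{x\in Y}M(x',x)u(x)$ such that
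\begin{enumerate}
\item the matrix $M$ is nonnegative and $\Gamma$-invariant, and has finitely many nonzero entries in each row and each column;
\item there are no two nonzero entries $M(x',x)$ and $M(y',y)$ with $x'<y'$ and $x>y$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemma:layers}
Let $\beta$ be a function on a grid $Y$ obtained by applying $r$ layers to the delta function at $0$ on $p\Z$. Then $\beta^{\otimes n}(x):=\beta(x_1)\cdots\beta(x_n)$ is a finite nonnegative linear combination of functions $F_{\J,a}$ with $a\in\A\cap Y^n$ and $\J=(J_0,\ldots,J_r)$.
\end{lemma}
\begin{proof}
We apply induction on $r$. The case $r=0$ is clear, as the stabilizer of $0$ is $\Wf$.

Let $M\ne0$ be a layer from $Y$ to $Y'$. By condition (2), the map $(x',x)\mapsto(x+x')/2$ identifies the support of $M$ with a grid $E$. The projections $f:E\to Y$ and $f':E\to Y'$ are weakly increasing and $\Gamma$-equivariant and have finite fibres. Applied coordinatewise, they commute with $W$ and take points of $\A$ to points of $\A$.

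The operator $M^{\otimes n}$ is the composition of the pull-back $f^*$, multiplication by a nonnegative $W$-invariant function, and the summation $f'_*$ along fibres. We have
$$
f^*F_{\J,a}=\sum_{z\in\A\cap E^n,\;f(z)=a}F_{\J,z},\qquad f'_*F_{\J,z}=\frac1{|W_z|}\,F_{(\J,J),f'(z)},
$$
where $W_J=W_{f'(z)}$. This proves the inductive step.
\end{proof}

\subsection{Splines}\label{splines} For $\theta>0$, we denote by $\epsilon_\theta$ the function $x\mapsto\theta^x$ on any grid.

\begin{lemma}\label{lemma:spline}
Let $\Theta$ be a set of $2n$ positive numbers that is closed under inversion, and let $\Sigma$ be a grid consisting of at most $n$ orbits of $\Gamma$. There is a product $M$ of at most $Cn^2$ layers, leading from $p\Z$ to $\Sigma$, such that $M\epsilon_\theta$ is a positive multiple of $\epsilon_\theta$ for any $\theta\in\Theta$.
\end{lemma}
\begin{proof}
We set $k:=2n$.

{\it Step 1: subdivision.} We pass from a grid $2g\Z$ to $g\Z$. Extension by zero is a layer taking $\epsilon_\theta$ to $(\epsilon_\theta+\epsilon'_\theta)/2$, where $\epsilon'_\theta(x):=(-1)^{x/g}\theta^x$. For each pair $\{\vartheta,\vartheta^{-1}\}\subset\Theta$, we then apply the operator
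$$
u(x)\mapsto u(x-g)+b_\vartheta\,u(x)+u(x+g),\qquad b_\vartheta:=\vartheta^g+\vartheta^{-g}\ge2 .
$$
It multiplies $\epsilon_\theta$ by $b_\vartheta+b_\theta$ and $\epsilon'_\theta$ by $b_\vartheta-b_\theta$. Together these $n$ operators kill all the $\epsilon'_\theta$.

Each of them is a product of two layers through $(g/2)\Z$. The first layer produces the function $v$ equal to $(b_\vartheta-2)u(x)$ on $g\Z$ and to $u(x-g/2)+u(x+g/2)$ elsewhere. The second takes $v$ to $v(x-g/2)+v(x)+v(x+g/2)$.

So after $O(n\log n)$ layers we arrive at a grid $g\Z\supset(p/2)\Z$ with $g\le p/(2k)$, each $\epsilon_\theta$ being taken to a positive multiple of $\epsilon_\theta$.

{\it Step 2: determinants.} For a finite multiset $I\subset\R$, consider the matrix whose rows are indexed by $\Theta$ in decreasing order and whose columns are the vectors
$$
(d/d\tau)^i(\theta^{-\tau})_{\theta\in\Theta},\qquad \tau\in I,\quad 0\le i<\text{multiplicity of }\tau,
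$$
ordered by $\tau$ and then by $i$. If $|I|=k$, let $[I]$ be its determinant. If $|I|=k-1$, let $[I]_\theta$ be its minor without the row $\theta$. These numbers are positive, since the exponential kernel is extended totally positive~\cite{Ka}.

As $\Theta$ is closed under inversion, $[I]$ is $\Gamma$-invariant and $[I+x]_\theta=\theta^x[I]_\theta$ for $x\in\R$. For $|K|=k-2$ and $a<b<c$, we have
\begin{equation}\label{eq:plucker}
[K,a,c]\,[K,b]_\theta=[K,b,c]\,[K,a]_\theta+[K,a,b]\,[K,c]_\theta ,
\end{equation}
where commas denote unions of multisets. This is the three-term Pl\"ucker relation in which the fourth column is the coordinate vector of $\theta$.

{\it Step 3: knot insertion.} A {\it knot set} is a locally finite $\Gamma$-stable multiset $T\supset g\Z$ with multiplicities at most $k-1$. A {\it window} of $T$ is a multiset of $k-1$ consecutive knots. The means of consecutive windows strictly increase, so we can identify the windows with the points of a grid $Y(T)$. Consider the functions $u^T_\theta(I):=[I]_\theta$ on it. For $T=g\Z$, we have $Y(T)=g\Z$, and $u^T_\theta$ is a positive multiple of $\epsilon_\theta$.

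Suppose that a knot set $T'$ is obtained from $T$ by adding one $\Gamma$-orbit, and that at least $k-1$ knots of $T$ lie strictly between any two points of this orbit. We claim that there is a layer taking every $u^T_\theta$ to $u^{T'}_\theta$.

A window $I$ of $T'$ is a window of $T$ unless it contains all copies in $T'$ of some point $b$ of the orbit. In the latter case $I=(K,b)$, where $(K,a)$ and $(K,c)$ are consecutive windows of $T$ and $a<b<c$. By the separation assumption, at most one such $I$ lies between two consecutive windows of $T$. In the first case we copy the old value, and in the second we use~(\ref{eq:plucker}). The coefficients are positive, $\Gamma$-invariant and independent of $\theta$, which proves the claim.

We first add the orbits of $0$ and $p/2$ repeatedly until they have multiplicity $k-1$. The separation assumption holds, as $g\le p/(2k)$. After that it holds for any orbit. So we can raise the multiplicity of every orbit in $\Sigma$ to $k-1$. This takes at most $(n+2)k$ layers in total.

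Now each $y\in\Sigma$ is the mean of the window $(y,\ldots,y)$, at which $u^T_\theta$ equals $\theta^y[0,\ldots,0]_\theta$. The last layer is the restriction to $\Sigma$.
\end{proof}

\subsection{Lower bound}

\begin{theorem}\label{theorem:A}
There is an absolute constant $C$ with the following property. Let $G$ be $\GL_n$ or a simple simply connected group, with Coxeter number $h$, in characteristic $p>h$. Then
$$
\rat(\lm,t)\ge1-\frac{Ch^{13}}{\log p}
$$
for any restricted weight $\lm$ and any positive point $t$.
\end{theorem}
\begin{proof}
By~\cite{AJS}, any finite set of root systems is covered by enlarging $C$. The case of $\mathrm{SL}_n$ follows from that of $\GL_n$. So we can assume that $G$ is as at the beginning of this section, and also that $p>2h$. By continuity and $\Wf$-invariance, we can assume that $t^\alpha>1$ for all positive roots $\alpha$ and that the $2n$ numbers $t_i^{\pm1}$ are distinct, where $t_1,\ldots,t_n$ are the coordinates of $t$.

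Let $\Theta$ be the set of these numbers and $\Sigma$ the union of the $\Gamma$-orbits of the coordinates of $\lm+\rho$. Then $\Sigma^n\subset X$. Take $M$ as in Lemma~\ref{lemma:spline}, and let $\beta$ be the image under $M$ of the delta function at $0$. Since $M$ commutes with translation by $p$, there are $\gamma_i>0$ such that
\begin{equation}\label{eq:reproduce}
\sum_{j\in\Z}\beta(y-pj)\,t_i^{pj}=\gamma_i\,t_i^y\qquad\text{for all }y\in\Sigma .
\end{equation}
By Lemma~\ref{lemma:layers}, the function $F:=\beta^{\otimes n}$ is a nonnegative combination of functions $F_{\J,a}$ with $a\in X$ and $\ell(\J)\le l:=Cn^4$.

Let $f$ be $L_0(\lm)$ or $L_p(\lm)$. By the linkage principle, $f\Delta_\rho=\sum_{y\in\Sigma^n}n_ye^y$ for some integers $n_y$. The function $\psi(\nu):=\sum_yn_yF(y-p\nu)$ on $\Z^n$ is finitely supported and $\Wf$-antiinvariant. So~(\ref{eq:reproduce}) gives
$$
\gamma_1\cdots\gamma_n\,f(t)\,\Delta_\rho(t)=\sum_{\nu\in\Z^n}\psi(\nu)\,t^{p\nu}=\sum_{\nu\text{ strictly dominant}}\psi(\nu)\,\Delta_{p\nu}(t).
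$$
For strictly dominant $\nu$, set $\kappa_\nu:=-w_0(\nu-\rho)\in X^+$. Then $\Delta_{p\rho}\,\overline{\chi(\kappa_\nu)^{[p]}}=\Delta_{p\nu}$. Hence $\<\St\,F,f\chi(\kappa_\nu)^{[p]}\>$ is the constant term of $e^{p\nu}F\,\overline{f\Delta_\rho}$, which is $\psi(\nu)$. We have proved that
$$
f(t)=\sum_{\nu}\frac{\Delta_{p\nu}(t)}{\gamma_1\cdots\gamma_n\,\Delta_\rho(t)}\;\bigl\<\St\,F,\,f\chi(\kappa_\nu)^{[p]}\bigr\>,
$$
where $\nu$ runs over the strictly dominant elements of $\Z^n$.

The fractions are positive, since $\Delta_{p\nu}/\Delta_\rho$ is a Weyl character, and they are the same for both choices of $f$. Therefore Corollary~\ref{corollary:pairing} gives $\rat(\lm,t)\ge1-\delta(l)$. Finally, $\delta(l)\le Cn^{13}/\log p$ and $n\le h$.
\end{proof}

Taking $t=1$, we get the following result.

\begin{corollary}
If $p\ge\exp(Ch^{13}/\epsilon)$ with $0<\epsilon<1$, then for any restricted $\lm$ the errors of Lusztig's formula in all weight multiplicities add up to at most $\epsilon$ times the predicted dimension.
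\end{corollary}

\section{Large errors}

In Sections~\ref{near}--\ref{variety}, we work with $\GL_N$ and its Weyl group $S_N$. We fix a division of $\{1,\ldots,N\}$ into $q\le N$ consecutive {\it blocks} and a weakly decreasing $\eta^+\in\{-1,\ldots,-q\}^N$.

\subsection{Weights near $(p-1)\rho$}\label{near} For $\eta\in\Z^N$, let $V(\eta)$ be the simple $\mathfrak{gl}_N(\C)$-module with highest weight $\eta-\rho$. For $w\in S_N$ maximal in its left coset modulo the stabilizer of $\eta^+$, we set $\lm_w:=(p-1)\rho+w(\eta^+)$.

\begin{proposition}\label{proposition:near}
Let $p>2N^7$.
\begin{enumerate}
\item The multiplicity of $L_p(\lm_w)$ in $L_0(\lm_x)$ is $a_{x,w}$.
\item Let $\nu$ be a sum of at most $N^7$ simple roots. The multiplicity of $\lm_w-\nu$ in $L_0(\lm_w)$ equals that of $w(\eta^+)-\rho-\nu$ in $V(w(\eta^+))$.
\end{enumerate}
\end{proposition}
\begin{proof}
The multiplicity of $L_c(\lm_w)$ in $\chi(\lm_y)$ is ${}^cP_{y,w}$. For regular weights this is Soergel's theorem~\cite{So2} if $c=p$ (see also~\cite{W1}) and Lusztig's quantum character formula if $c=0$. The singular case follows by translation.

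A weight linked to $\lm_w$ that is not of the form $\lm_y$ differs from $\lm_w$ by at least $p-N>N^7$ in some coordinate. So such weights do not lie between the $\lm_y$, which proves (1), and they do not affect the multiplicities in (2). Down to depth $N^7$, the characters $\chi(\lm_y)$ agree with Verma characters. Hence (2) follows from the Kazhdan--Lusztig multiplicity formula for Verma modules.
\end{proof}

\subsection{Polynomials $B_A$} We call $\eta\in\Z^N$ {\it sorted} if it weakly increases on each block. The sorted elements of $S_N\eta^+$ correspond to maximal double coset representatives. For $\eta\in\{-1,\ldots,-q\}^N$, let $A(\eta)$ be the $q\times q$ matrix whose $ij$th entry is the number of coordinates in the $i$th block that equal $-j$.

Set $D:=\prod_{\alpha>0}(1-e^{-\alpha})$ and $\Xi_\eta:=e^\rho D\ch V(\eta)$. The latter is a linear combination of the $e^\xi$ with $\xi\in S_N\eta$. For sorted $\eta$, let $B_{A(\eta)}\in\Z[z_{ij}]$ be obtained from $\Xi_\eta$ by replacing each $e^\xi$ with the monomial $z^{A(\xi)}$. Varying $N$ and the blocks, and allowing empty blocks for this purpose, we get $B_A$ for all matrices $A$ with nonnegative integer entries.

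These polynomials form the dual canonical basis of quantum matrices at quantum parameter $1$~\cite{Br}. We use two of its properties.
\begin{enumerate}
\item[(B1)] $B_AB_{A'}-B_{A+A'}$ and $z^A-B_A$ are nonnegative combinations of basis elements~\cite{JZ}.
\item[(B2)] Let $\Pi$ be the product of the $2q-1$ minors of $(z_{ij})$ that occupy its upper right or lower left corner, the determinant being taken once. Then $\Pi B_A=B_{A+\mathbf 1}$, where all entries of $\mathbf1$ equal $1$~\cite[Theorem~5.2]{Z}.
\end{enumerate}

We fix the matrix $g:=(4^{ij})_{i,j=1}^q$ and two positive points $t^\circ$ and $t$. For $k$ in the $i$th block, their coordinates are
\begin{equation}\label{eq:t}
t^\circ_k:=4^{-i},\qquad t_k:=4^{-i}\exp(-k/N^4).
\end{equation}
Thus $B_{A(\eta)}(g)=\Xi_\eta(t^\circ)$.

\begin{lemma}\label{lemma:evaluation}
We have $B_A(g)>0$ for all $A$. If $\eta\in S_N\eta^+$ is sorted and $N\ge8$, then
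$$
\tfrac12B_{A(\eta)}(g)\le\Xi_\eta(t)\le2B_{A(\eta)}(g).
$$
\end{lemma}
\begin{proof}
Let $\mathfrak{gl}_N=\mathfrak u^-\oplus\mathfrak l\oplus\mathfrak u$ be the decomposition given by the blocks, and write accordingly $D=D_{\mathfrak l}D_{\mathfrak u}$. Let $\eta$ be sorted. We label highest weight $\mathfrak l$-modules with the same shift by $\rho$.

Grade $U(\mathfrak u^-)$ and $V(\eta)$ so that lowering the weight by $\nu$ with $(t^\circ)^{-\nu}=4^{-j}$ has degree $j$. Then the component $V_j$ is a quotient of the tensor product of $U(\mathfrak u^-)_j$ and the Verma $\mathfrak l$-module labelled $\eta$. Let $r_j$ be the number of composition factors of $V_j$ with sorted labels. Each Verma module has exactly one such factor, its socle. So $r_0=1$ and $r_j\le\dim U(\mathfrak u^-)_j$. We set
$$
\zeta(s):=\sum_{j\ge0}r_j4^{-j}\exp(sj).
$$

For the simple $\mathfrak l$-module labelled $\xi$, consider its character multiplied by $e^\rho D_{\mathfrak l}$. If $\xi$ is sorted, this product is $e^\xi$. Otherwise it is antiinvariant under a simple reflection of $\mathfrak l$, and so vanishes at $t^\circ$. In both cases it is nonnegative at $t$. Hence
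\begin{equation}\label{eq:zeta}
\Xi_\eta(t^\circ)=D_{\mathfrak u}(t^\circ)\,(t^\circ)^\eta\,\zeta(0)>0,
\end{equation}
which proves the first claim. We also see that $(e^\rho D_{\mathfrak l}\ch V_j)(t)$ is at least the sum of the $r_j$ numbers $t^\xi$ over the sorted factors.

We claim that it is at most a similar sum, in which the coordinates of each $\xi$ may be permuted within blocks. If $\eta_k\le\eta_{k+1}$, the $k$th negative simple root vector acts injectively on $V(\eta)$, since the vectors on which it is locally nilpotent form a proper submodule. So the socle of $V_j$ contains only sorted factors. Their injective hulls in category $\mathcal O$ are projective and have Verma flags. Therefore $V_j$ has a filtration by nonzero submodules of Verma modules. Each of these contains exactly one sorted factor, whence the claim.

All these labels $\xi$ satisfy $\sum_k|\xi_k|\le N^2+2j$, so that
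$$
\bigl|\log t^\xi-\log(t^\circ)^\xi\bigr|\le1/N+2j/N^3 .
$$
Thus $\Xi_\eta(t)/\bigl(D_{\mathfrak u}(t)(t^\circ)^\eta\bigr)$ lies between $e^{-1/N}\zeta(-2/N^3)$ and $e^{1/N}\zeta(2/N^3)$.

The function $\log\zeta$ is convex, $\zeta(0)\ge1$ and $\zeta(\log2)\le2^{N^2}$. Hence $|\log\zeta(s)-\log\zeta(0)|\le N^2|s|$ for $|s|\le\log2$. Moreover, $1\le D_{\mathfrak u}(t)/D_{\mathfrak u}(t^\circ)\le e^{1/N}$. Comparing with~(\ref{eq:zeta}), we get $|\log\Xi_\eta(t)-\log\Xi_\eta(t^\circ)|\le4/N<\log2$.
\end{proof}

Set $R_{ij}(A):=\sum_{i'\le i,\,j'\le j}A_{i'j'}$. The constant in the next lemma does not depend on $N$.

\begin{lemma}\label{lemma:lipschitz}
Let $A$ and $A'$ have the same row and column sums, and let $0\le R_{ij}(A)-R_{ij}(A')\le3$ for all $i,j$. Then $B_{A'}(g)\ge2^{-12q^2}B_A(g)$.
\end{lemma}
\begin{proof}
The entries of $A-A'$ are at least $-6$. So (B1), (B2) and Lemma~\ref{lemma:evaluation} give
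$$
B_A(g)\,\Pi(g)^6=B_{A+6\cdot\mathbf1}(g)\le B_{A'}(g)\,g^{A-A'+6\cdot\mathbf1}.
$$
By Vandermonde's formula, a minor of $g$ with $k$ consecutive rows and columns equals the product of its diagonal entries times $\prod_{1\le a<b\le k}(1-4^{a-b})\ge2^{-k}$. Hence $\Pi(g)\ge2^{-q^2}g^{\mathbf1}$. Summation by parts gives
$$
\sum_{i,j}ij\,(A-A')_{ij}=\sum_{i,j}\bigl(R_{ij}(A)-R_{ij}(A')\bigr)\le3q^2,
$$
that is, $g^{A-A'}\le2^{6q^2}$.
\end{proof}

\subsection{An intersection form}\label{variety}

\begin{lemma}\label{lemma:torsion}
Let $r\ge3$, and let each of $M_1$ and $M_2$ be a product of $r$ integers from $\{1,\ldots,H\}$. Suppose that $p$ divides $3M_1M_2-M_1-M_2$. Set $N:=8rH+2r+1$ and $q:=2r+6$. Then for suitable blocks and $\eta^+$, there are maximal double coset representatives $x\ne w$ such that $a_{x,w}\ne0$ and the matrices $A:=A(x(\eta^+))$ and $A':=A(w(\eta^+))$ satisfy the hypothesis of Lemma~\ref{lemma:lipschitz}.
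\end{lemma}
\begin{proof}
Write $M_i=m_{i1}\cdots m_{ir}$. We set $m:=rH$ and $s_i:=\sum_j(m_{ij}-1)\le m-3$. Let $d:=q-1$ and
$$
(n_1,\ldots,n_d):=(m_{11},\ldots,m_{1r},\,m,\,2m-1-s_1,\;m_{21},\ldots,m_{2r},\,m,\,2m-1-s_2,\;3).
$$
The sum of these numbers is $6m+2r+1$. We write $\C^N=Y\oplus Z$, where $Y=Y_1\oplus\cdots\oplus Y_d$, $\dim Y_j=n_j$ and $\dim Z=2m$. For an interval $I\subset[1,d]$, we set $Y_I:=\bigoplus_{j\in I}Y_j$.

Let $\mathcal I$ consist of the following intervals $I$, each with a number $k_I$: the singletons, with $k_I=1$; the intervals $I_1:=[1,r+2]$ and $I_2:=[r+3,2r+4]$, with $k_I=2$; the interval $[1,d]$, with $k_I=3$. Let $\mathcal F$ be the variety of families $(U_I)_{I\in\mathcal I}$ of subspaces of $Z$ such that $\dim U_I=k_I$ and $U_I\subset U_{I'}$ for $I\subset I'$. It is a tower of Grassmann bundles of dimension
$$
3(2m-3)+4+2(r+2)+2=6m+2r+1 .
$$
This is also the rank of the vector bundle $\mathcal N:=\bigoplus_j\mathrm{Hom}(Y_j,U_{\{j\}})$ on $\mathcal F$.

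{\it Step 1: the Euler number of $\mathcal N$ is $\pm(3M_1M_2-M_1-M_2)$.} Up to sign, it is the integral of $\prod_jc_1(U_{\{j\}}^*)^{n_j}$. Recall the push-forward formula for the bundle of $k$-dimensional subspaces $U'$ of a bundle $U$ of rank $k+a$. It takes the Schur class $s_\mu(U'^*)$ to $s_{\mu-(a^k)}(U^*)$, or to zero if $\mu_k<a$.

Denote by $[a]$ the $a$-dimensional simple $\mathrm{SL}_2(\C)$-module, and by $c_i(a)$ its multiplicity in $\bigotimes_{j\in I_i}[n_j]$. Pushing forward to the Grassmannian $\mathrm{Gr}(3,2m)$, we get
$$
\sum_{\mu,\nu}c_1(\mu_1-\mu_2+1)\,c_2(\nu_1-\nu_2+1)\int s_\mu s_\nu s_{(1)},
$$
where $\mu$ and $\nu$ run over the partitions of $3m-5$ with at most two parts. By Pieri's rule, the integral is $1$ if $\nu$ is obtained by removing a box from the complement $(2m-3,\,2m-3-\mu_2,\,2m-3-\mu_1)$ of $\mu$, and is $0$ otherwise. Hence each of $\mu$ and $\nu$ must be $(2m-3,m-2)$ or $(2m-4,m-1)$, and they cannot both be the latter. So our sum is
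$$
c_1(m)\,c_2(m)+c_1(m-2)\,c_2(m)+c_1(m)\,c_2(m-2).
$$
We have
$$
[m]\otimes[2m-1-s_i]=[m-s_i]\oplus[m-s_i+2]\oplus\cdots\oplus[3m-2-s_i].
$$
The module $Q_i:=\bigotimes_j[m_{ij}]$ has dimension $M_i$ and lowest weight $-s_i$, of multiplicity one. For $a>s_i$, the module $[a]\otimes Q_i$ is the sum of the $[a+\omega]$ over the weights $\omega$ of $Q_i$. The number $c_i(a)$ counts those of these summands that occur in the last display. All of them occur if $a=m$, and all but the lowest one if $a=m-2$. Thus $c_i(m)=M_i$ and $c_i(m-2)=M_i-1$, as required.

{\it Step 2: a map to a flag variety.} We take blocks of sizes $n_1,\ldots,n_d,2m$, and let the values $-1,\ldots,-q$ occur in $\eta^+$ with multiplicities $n_d,\ldots,n_1,2m$. Let $P$ be the stabilizer of the subspaces $E_j:=Y_{[1,j]}$. Consider the variety of flags $G_d\subset\cdots\subset G_1\subset\C^N$ with $\dim G_i=\dim Y_{[i,d]}$, and set $G_{d+1}:=0$. Its $P$-orbits correspond to the sorted $\eta\in S_N\eta^+$, with $R_{ij}(A(\eta))=\dim(E_i\cap G_{d+1-j})$ for $i,j\le d$.

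For $\phi\in\mathcal S:=\mathrm{Hom}(Y,Z)$, let $G_i(\phi)$ be the graph of the restriction of $\phi$ to $Y_{[i,d]}$. Let $x$ label the orbit of the flag $G_\bullet(0)$. The standard open cell around this flag is $P'\times\mathcal S$, where $P'\subset P$ is the block unitriangular subgroup of $\GL(Y)$. The orbit of $x$ meets this cell in $P'\times\{0\}$. So $\mathcal S$ is a transversal slice and $\Omega:=P\mathcal S$ is open. On $\mathcal S$, we have $E_j\cap G_i=0$ for $i>j$ and
\begin{equation}\label{eq:ranks}
\dim(E_j\cap G_i)=\dim Y_{[i,j]}-\dim\phi(Y_{[i,j]})\qquad\text{for }i\le j .
\end{equation}

Let $\widetilde\Omega$ consist of flags in $\Omega$ together with subspaces $K_I\supset E_j+G_i$, one for each $I=[i,j]\in\mathcal I$, such that $\dim K_I=\dim Y+k_I$ and $K_I\subset K_{I'}$ for $I\subset I'$. The projection $\pi:\widetilde\Omega\to\Omega$ is proper and $P$-equivariant.

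Over $\mathcal S$, the space $E_j\oplus G_{j+1}$ is complementary to $Z$, and $E_j+G_i=E_j\oplus G_{j+1}\oplus\phi(Y_I)$. Therefore setting $U_I:=K_I\cap Z$ identifies $\pi^{-1}(\mathcal S)$ with the total space of $\mathcal N$ and $\pi^{-1}(0)$ with its zero section. In particular, $\widetilde\Omega$ is smooth. Choosing the $U_I\supset\phi(Y_I)$ from the largest interval down, we see that any nonempty fibre of $\pi$ is a tower of Grassmann bundles.

{\it Step 3: summands.} By Step 2, the complex $\pi_*\F[\dim\widetilde\Omega]$ is parity for any field $\F$, and its graded character does not depend on $\F$. By~\cite[Section~3]{JMW}, the multiplicity in it of the unshifted parity sheaf of $x$ is the rank over $\F$ of the intersection form on the top homology of $\mathcal F$. This form is the $1\times1$ matrix calculated in Step 1. So the multiplicity is $1$ in characteristic $0$ and $0$ in characteristic $p$.

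Expand the character in the Kazhdan--Lusztig basis. We see that in characteristic $p$ there must be a summand labelled by some $w\ne x$ with $a_{x,w}\ne0$. The support of this summand is the closure of a $P$-orbit in the image of $\pi$, so $w$ is a maximal double coset representative. This orbit contains a point $\phi\in\mathcal S$ of rank at most $3$. It remains to apply~(\ref{eq:ranks}).
\end{proof}

\subsection{A congruence}

\begin{lemma}\label{lemma:congruence}
Let $H\ge17$ be an integer and $u:=\lfloor\log p/\log H\rfloor$. Suppose that $u\ge6$ and $u\log H\le H^{1/8}$. Then $p$ divides $3M_1M_2-M_1-M_2$ for some products $M_1$ and $M_2$ of $2u$ integers from $\{1,\ldots,H\}$.
\end{lemma}
\begin{proof}
There are at least $H/\log H$ primes not exceeding $H$. Products of $u$ of them are less than $p$, and the number of distinct products is at least
$$
\bigl(H/(u\log H)\bigr)^u\ge H^{7u/8}\ge H^{3(u+1)/4}>p^{3/4}.
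$$
Let $\mathcal P\subset\Z/p\Z$ be the set of their inverses. Hart and Iosevich~\cite{HI} proved that $\mathcal P\mathcal P+\mathcal P\mathcal P$ contains all nonzero residues whenever $|\mathcal P|>p^{3/4}$. So we can solve $M_1^{-1}+M_2^{-1}\equiv3\pmod p$.
\end{proof}

\subsection{Upper bound}

\begin{theorem}\label{theorem:B}
For any $0<\epsilon<1$, there is $c_\epsilon>0$ such that the following holds for all sufficiently large $n$. For every prime $p$ with $n<p\le n^{c_\epsilon\sqrt{\log n}}$, there are a restricted weight $\lm$ of $\GL_n$ and a positive point $t$ with
$$
\rat(\lm,t)\le\exp(-n^{1-\epsilon}).
$$
\end{theorem}
\begin{proof}
Set $\gamma:=\epsilon/10$, $H:=\lfloor n^\gamma\rfloor$ and $u:=\lfloor\log p/\log H\rfloor$. Then $10\le u\le(2c_\epsilon/\gamma)\sqrt{\log n}$. For large $n$, Lemmas~\ref{lemma:congruence} and~\ref{lemma:torsion} apply with $r=2u$ and give $N$, $q$, $x$ and $w$. We have $q\le5u$ and $n^\gamma\le N\le n^{1.1\gamma}$, whence $2N^7<p$. We choose $c_\epsilon$ so small that
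$$
\delta:=2^{-12q^2-4}\ge n^{-\gamma}
$$
for large $n$.

We first work in $\GL_N$, with $t$ given by~(\ref{eq:t}). Let $y\in\{x,w\}$ and $\eta:=y(\eta^+)$. Both numbers
$$
t^{-(p-1)\rho}L_0(\lm_y)(t)\qquad\text{and}\qquad\Xi_\eta(t)/D(t)
$$
have the form $t^\eta\sum_\nu m_\nu t^{-\nu}$, where $m_0=1$ and $m_\nu$ lies between $0$ and Kostant's partition function. By Proposition~\ref{proposition:near}(2), their coefficients agree for $\nu$ of height at most $N^7$. We have $t^{-\alpha}\le\exp(-N^{-4})$ for every simple root $\alpha$. So in either sum the remaining terms $m_\nu t^{-\nu}$ contribute at most
$$
e^{-N^3/2}\prod_{\alpha>0}(1-t^{-\alpha/2})^{-1}\le e^{-N^3/2}(4N^4)^{N^2}\le1 .
$$
Hence the two numbers differ by a factor of at most $2$. Lemmas~\ref{lemma:evaluation} and~\ref{lemma:lipschitz} now give $L_0(\lm_w)(t)\ge\delta\,L_0(\lm_x)(t)$. As $a_{x,w}\ge1$, Proposition~\ref{proposition:near}(1) implies
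$$
L_p(\lm_x)(t)+L_p(\lm_w)(t)\le L_0(\lm_x)(t)\le\frac{L_0(\lm_x)(t)+L_0(\lm_w)(t)}{1+\delta}.
$$
Therefore $\rat(\lm_y,t)\le(1+\delta)^{-1}$ for $y=x$ or for $y=w$.

Write this $\lm_y$ as $\mu+p\kappa$ with $\mu$ restricted. Then $\<\kappa,\alpha^\vee\>\in\{0,1\}$ for all simple $\alpha$. So $\kappa$ lies in the lowest alcove and $L_p(\kappa)=\chi(\kappa)$. By~(\ref{eq:steinberg}), we get $\rat(\mu,t)\le(1+\delta)^{-1}$.

Now set $k:=\lfloor n/N\rfloor$ and consider the Levi subgroup $\GL_N^k\times\GL_1^{n-kN}$ of $\GL_n$. Let $\lm$ be the weight that equals $\mu$, twisted by a power of the determinant, on each factor $\GL_N$. We choose the twists and the remaining coordinates so that adjacent coordinates belonging to different factors are equal. Then $\lm$ is restricted.

The part of $L_c(\lm)$ supported on weights that differ from $\lm$ by sums of roots of the Levi subgroup is the simple character of this subgroup. This is Smith's theorem~\cite{Sm} for $c=p$, and the same proof applies for $c=0$. Let $t(s)$ be the positive point that equals $s^{-j}t$ on the $j$th factor if this factor is $\GL_N$, and $s^{-j}$ otherwise. As $s\to\infty$, the above part dominates both characters, so $\rat(\lm,t(s))\to\rat(\mu,t)^k$. Since $k\delta\ge n^{1-3\gamma}$, we get
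$$
\rat(\lm,t(s))\le2(1+\delta)^{-k}\le\exp(-n^{1-\epsilon})
$$
for large $s$.
\end{proof}

The number $\rat(\lm,t)$ is a weighted mean of the ratios of true to predicted weight multiplicities. This gives the following result.

\begin{corollary}
Fix $a>1$ and $0<\epsilon<1$. For all sufficiently large $n$ and every prime $n<p\le n^a$, some restricted simple $\GL_n$-module has a weight multiplicity that is at most $\exp(-n^{1-\epsilon})$ times the nonzero value given by Lusztig's formula.
\end{corollary}

\end{document}
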